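\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\renewcommand{\r}{{\mathbf r}}
\newcommand{\n}{{\mathbf n}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CP}{{\mathcal P}}

\begin{document}

\title{Poincar\'e cycles and exponential mixing\\ for equilibrium states of Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the collision map of an arbitrary planar Sinai billiard with finite horizon, and a H\"older potential whose pressure exceeds its largest ergodic average. We prove that the potential has a unique equilibrium state, and that the return time to a Markov rectangle has an exponential moment. In particular the measure of maximal entropy mixes exponentially fast on every table, which answers a question of Demers and Liverani. We deduce an analytic free energy, large deviations and a central limit theorem for Poincar\'e cycles, and we count periodic orbits with an exponentially small relative error. No condition on recurrence to the singularities is needed. The proof counts the itineraries of trajectories with two tangencies.
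\end{abstract}

\section{Introduction}

Let $T$ be an ergodic transformation of a probability space $(M,\mu)$ and let $A$ be a set of positive measure. For $x\in A$, write $\r^n_A(x)$ for the $n$th positive integer $k$ such that $T^kx\in A$. The differences $\r_A^{n}-\r_A^{n-1}$ are the Poincar\'e cycles of $A$. With $\mu_A=\mu(\cdot\,|A)$, Kac's formula and the ergodic theorem give
\begin{equation}\label{kac}
\lim_{n\to\infty}\frac{\r^n_A}{n}=\frac1{\mu(A)}\qquad\mu_A\text{-almost everywhere.}
\end{equation}

Chazottes and Leplaideur \cite{CL} described the fluctuations in \eqref{kac} when $T$ is Axiom A, $\mu$ is the equilibrium state of a H\"older potential and $A$ is a Markov rectangle. They showed that the cycles have an analytic free energy, from which large deviations and a central limit theorem follow (see \cite{LS} for other sets). Their argument rests on the fact that removing a rectangle lowers the pressure, so that the cycles have an exponential moment. Such a moment is also the hypothesis from which Young \cite{Y1,Y2} derives exponential mixing.

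Our purpose is to establish this theory for Sinai billiards, where there is no finite Markov partition. For the Liouville measure it is known \cite{Y1,RY}, and exponential mixing is known for a range of geometric potentials \cite{BD2}. For H\"older potentials it has remained open, even for the zero potential.

Baladi and Demers \cite{BD1} constructed a unique measure of maximal entropy under a condition of sparse recurrence to the singularities. Other potentials and the billiard flow are treated under related conditions in \cite{Ca,BCD}. Demers and Korepanov \cite{DK} proved polynomial mixing under a stronger condition, and superpolynomial mixing for tables of bounded complexity. Recently Climenhaga and Day \cite{CD} obtained existence and uniqueness of the measure of maximal entropy for every table, by working on the shift space. Whether it mixes exponentially is Problem 8.1 in the survey \cite{DL}. The difficulty is that repeated grazing collisions can stretch a curve of length $\eps$ to unit size in about $\log\log(1/\eps)$ steps. Metric neighborhoods of the singularities may therefore carry too much mass.

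Our main result (Theorem \ref{main}) gives the exponential moment, and exponential mixing, for every table. We measure closeness to a singularity by words alone. An invariant manifold can only be cut short if the orbit shares a long word with a trajectory that has two tangencies. Such a trajectory is essentially determined by its itinerary between the tangencies, so one half of the word nearly determines the other half. These words therefore have small pressure, however strongly curves are stretched along them. The times that they do not obstruct form a set with an exact Markov property.

Passing from an entropy gap for obstructions to a tower is an idea found, for other systems, in \cite{Bu,Cl,BCS}. The convexity behind Lemmas \ref{contr} and \ref{double} is classical \cite{St,BFK}. Once the rectangle is built we use induced transfer operators, as in \cite{CL}.

\medskip
{\it Outline of the article.} The results are stated in Section \ref{results}. Section \ref{prep} contains the geometry, the pressure estimate and the construction of the induced system. Theorem \ref{main} is proved in Section \ref{proofmain} and the other theorems in Section \ref{others}.

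\section{Statement of results}\label{results}

Background on billiards can be found in \cite{CM}.

\medskip
{\bf Assumptions.} The table is the torus $\mathbb T^2$ minus finitely many disjoint closed convex scatterers, whose boundaries are $C^3$ with positive curvature. We lift the scatterers to the plane. The horizon is finite: every straight line meets the interior of a scatterer. Let $T:M\to M$ be the collision map. A point is \emph{regular} if its trajectory is nowhere tangent to a scatterer.

The \emph{symbol} of a flight is the ordered pair of lifted scatterers that it joins, up to translation. There are finitely many symbols. Let $(X,\sigma)$ be the closure of the set of itineraries of regular points. By Lemma \ref{contr} below, an itinerary determines its point, and this correspondence extends to a H\"older map $\pi:X\to M$. We identify regular points with their itineraries.

``H\"older'' means H\"older on $X$. This covers H\"older functions on $M$, the flight length $\ell$, and indicators of cylinders. We write $P(\cdot)$ for the pressure on $X$, $h=P(0)$, and $S_n\psi$ for Birkhoff sums. We fix a H\"older potential $\varphi$ such that
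\begin{equation}\tag{H}\label{H}
P(\varphi)>\max\Big\{\int\varphi\,d\nu:\ \nu\text{ is a $\sigma$-invariant probability}\Big\}.
\end{equation}

\begin{theorem}\label{main}
Under these assumptions $\varphi$ has a unique equilibrium state $\mu$. It is carried by the regular points, it charges all nonempty cylinders and all nonempty open subsets of $M$, and it has the following properties.

\noindent 1. There is a set $\Lambda$ with $\mu(\Lambda)>0$ whose first return map is a full shift on a countable alphabet. The measure $\mu_\Lambda$ is Gibbs, the values of $\r^1_\Lambda$ have greatest common divisor $1$, and $\int e^{\alpha\r^1_\Lambda}d\mu_\Lambda<\infty$ for some $\alpha>0$.

\noindent 2. For each H\"older exponent there are $C,c>0$ such that
$$
\Big|\int\psi\cdot\chi\circ T^n\,d\mu-\int\psi\,d\mu\int\chi\,d\mu\Big|\le Ce^{-cn}\|\psi\|_{\rm H\ddot ol}\|\chi\|_{\rm H\ddot ol}\qquad(n\ge0).
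$$

\noindent 3. For H\"older $\psi$, the map $t\mapsto P(\varphi+t\psi)$ is analytic near $0$. The sums $n^{-1/2}S_n(\psi-\int\psi\,d\mu)$ converge in law to a centered normal variable whose variance is the second derivative of this map at $0$. The variance vanishes only if $\psi-\int\psi\,d\mu$ is a measurable coboundary.
\end{theorem}

Now let $A$ be a finite union of cylinders with $\emptyset\ne A\ne X$. An example is the set of collisions with one scatterer, when there are several. Let $J$ be the largest open interval containing $0$ on which $\varphi+t\one_A$ satisfies \eqref{H}, and put $p(t)=P(\varphi+t\one_A)-P(\varphi)$.

\begin{theorem}[Large deviations]\label{LD}
The set $I=-p(J)$ is an open interval containing $0$. For $\alpha\in I$ the free energy
$$
\Psi(\alpha)=\lim_{n\to\infty}\frac1n\log\int e^{\alpha\r^n_A}\,d\mu_A
$$
exists, and $\Psi(-p(t))=-t$ for $t\in J$. The function $\Psi$ is analytic on $I$, with $\Psi''>0$ and $\Psi'(0)=1/\mu(A)$. If $\alpha\in I$, $\alpha>0$ and $u=\Psi'(\alpha)$, then
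$$
\lim_{n\to\infty}\frac1n\log\mu_A\{\r^n_A\ge nu\}=\Psi(\alpha)-\alpha u<0 .
$$
For $\alpha<0$ the same holds with the event $\{\r^n_A\le nu\}$.
\end{theorem}

\begin{theorem}[Central limit theorem]\label{CLT}
Under $\mu_A$, the variables $n^{-1/2}(\r^n_A-n/\mu(A))$ converge in law to a centered normal variable of variance $\Psi''(0)>0$.
\end{theorem}

The same construction counts periodic orbits.

\begin{theorem}[Periodic orbits]\label{per}
There is $c>0$ such that the number of regular fixed points of $T^n$ is $e^{hn}\big(1+O(e^{-cn})\big)$.
\end{theorem}

\noindent{\bf Remarks}
\begin{enumerate}
\item The Liouville measure has positive entropy, so $h>0$. Hence \eqref{H} holds for $\varphi=0$, and whenever $\sup\varphi-\inf\varphi<h$. An ergodic $T$-invariant measure that charges the nonregular points is carried by the trajectories with two tangencies. These are countably many (see the proof of Lemma \ref{double}), so its entropy is zero. All other ergodic measures are measures on $X$. Thus for $\varphi=0$, $\mu$ is the measure of maximal entropy of $T$, and item 2 answers \cite[Problem 8.1]{DL}.

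\item Let $h_1>0$ solve $P(-h_1\ell)=0$. Since $\inf\ell>0$, the potential $-h_1\ell$ satisfies \eqref{H}. By Abramov's formula, every finite horizon Sinai billiard \emph{flow} has a unique measure of maximal entropy. This removes the extra hypothesis of \cite{BCD}.

\item Condition \eqref{H} cannot be weakened. If it fails, a measure maximizing $\int\varphi\,d\nu$ is an equilibrium state of zero entropy. So \eqref{H} is equivalent to the existence of a unique equilibrium state together with positivity of its entropy.

\item Let $P'$ be the pressure of $\varphi$ on the orbits that avoid $A$. If $P'$ exceeds the right side of \eqref{H}, then $J\supset(-\infty,0]$. Since $p(t)\to P'-P(\varphi)$ as $t\to-\infty$, the interval $I$ then extends up to $\alpha_0=P(\varphi)-P'$, the critical value found in \cite{CL}. We make no claim about $\Psi$ outside $I$.
\end{enumerate}

\section{Preparatory lemmas}\label{prep}

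\subsection{Notations}

We use the coordinates $(r,\theta)$ on $M$, arclength and angle of reflection. Put $\mathcal S_0=\{|\theta|=\pi/2\}$ and $\mathcal S_{\pm n}=\bigcup_{0\le i\le n}T^{\mp i}\mathcal S_0$. Regular points are dense, and Liouville almost every point has stable and unstable manifolds of positive length. We need three further standard facts.

\begin{itemize}
\item[(B1)] There are $0<k_1<k_2$ such that, for every $n\ge1$, $\mathcal S_n\setminus\mathcal S_0$ consists of $C^1$ arcs with slopes $d\theta/dr$ in $[-k_2,-k_1]$, and $\mathcal S_{-n}\setminus\mathcal S_0$ of arcs with slopes in $[k_1,k_2]$ \cite[Chapter 4]{CM}.

\item[(B2)] There is $K$ such that, for all $p\in M$ and $n\geq 1$, the regular points close enough to $p$ have at most $Kn$ different words $x_{[0,n)}$, and at most $Kn$ different words $x_{[-n,0)}$. This is Bunimovich's linear bound on the number of singularity curves through a point \cite[Lemma 5.2]{BD1}.

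\item[(B3)] Let $W$ be an arc of an unstable manifold and $V$ an arc of a stable manifold. For every large $n$ there is $p\in W\setminus\mathcal S_n$ with $T^np\in V$. Indeed all large forward images of $W$, and all large backward images of $V$, have smooth components that cross a fixed Cantor rectangle of positive Liouville measure \cite[\S\S7.11--7.12]{CM}.
\end{itemize}

We normalize $P(\varphi)=0$ and write $P_\nu=h_\nu+\int\varphi\,d\nu$. All words are words of $X$. The \emph{weight} of $u$ is $\|u\|=\sup_{[u]}\exp S_{|u|}\varphi$. Since $\varphi$ is H\"older, $\|uv\|\le\|u\|\,\|v\|\le C\|uv\|$ whenever $uv$ is a word. The definition of pressure and \eqref{H} give $\kappa>0$ such that, for every $\eps>0$,
\begin{equation}\label{weights}
Z_n:=\sum_{|u|=n}\|u\|\le C_\eps e^{\eps n},\qquad \|u\|\le Ce^{-\kappa|u|}.
\end{equation}
The constants $C,c>0$ may change from line to line.

\subsection{Trajectories with a common itinerary}

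Consider two broken lines whose vertices $q_j,q_j'$ lie on the same lifted scatterers and obey the law of reflection, tangential reflections being allowed. Let $v_j$ and $\ell_j$ be the direction and length of $[q_j,q_{j+1}]$, and $\n_j$ the outer normal at $q_j$. Then $v_j-v_{j-1}=2\cos\theta_j\,\n_j$. Putting $E_j=\langle v_j-v'_j,\,q_j-q'_j\rangle$, we get
\begin{equation}\label{energy}
\begin{split}
E_j-E_{j-1}={}&\tfrac12(\ell_{j-1}+\ell'_{j-1})\,|v_{j-1}-v'_{j-1}|^2\\
&+2\cos\theta_j\langle\n_j,q_j-q'_j\rangle+2\cos\theta'_j\langle\n'_j,q'_j-q_j\rangle .
\end{split}
\end{equation}
By convexity, both scalar products are at least $c|q_j-q'_j|^2$.

\begin{lemma}\label{contr}
Regular points with the same symbols on $[-n,n]$ are at distance at most $Ce^{-cn}$.
\end{lemma}

\begin{proof}
By finite horizon and compactness there are $m\geq1$ and $c_0>0$ such that, among any $m$ consecutive collisions, one has $\cos\theta\ge c_0$. We claim that
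\begin{equation}\label{claim}
|q_j-q'_j|^2+|v_j-v'_j|^2\le C\xi^2,\qquad\text{where }\xi^2=E_{j+1}-E_{j-m}.
\end{equation}
We may assume that $\xi$ is small. By \eqref{energy}, $|v_i-v_i'|\le C\xi$ for $j-m\le i\le j$, and $|q_i-q_i'|\le C\xi$ for some $i\in(j-m,j]$. Suppose that the last bound holds at $k-1$, with $k\le j$. If $\cos\theta_k\ge1/2$, it holds at $k$ by \eqref{energy}. Otherwise $v_k+v_{k-1}$ has length at least $\sqrt3$ and is orthogonal to $\n_k$, while $v'_k+v'_{k-1}$ is within $C\xi$ of it and orthogonal to $\n_k'$. The normals $\n_k,\n_k'$ are close, because the incoming rays are close. So $|\n_k-\n'_k|\le C\xi$, and $|q_k-q_k'|\le C\xi$ by positivity of the curvature. This proves \eqref{claim}.

The sequence $D_k=E_k-E_{-k}$ is nonnegative, nondecreasing and bounded. For $m\le k\le n-m$, \eqref{claim} gives
$$D_{k-m}\le|E_k|+|E_{-k}|\le C(D_{k+m}-D_{k-m}).$$
Hence $D_m\le Ce^{-cn}$, and \eqref{claim} with $j=0$ concludes.
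\end{proof}

By passing to limits, every $x\in X$ defines a billiard trajectory with collisions $\pi\sigma^jx$ at points $q_j$. \emph{Flight $j$} is the closed segment $[q_j,q_{j+1}]$. The trajectory may have \emph{tangencies} with scatterers, either at some $q_j$ or inside a flight. Having a tangency on flight $0$ is a closed condition on $x$, and a sequence without tangencies is the itinerary of a regular point.

\begin{lemma}\label{double}
There is $C$ such that, for every $s\geq0$ and every word $u_0\dots u_s$, the sequences $e\in X$ with $e_{[0,s]}=u$ and two distinct tangencies, on flights $0$ and $s$, have at most $C$ images $\pi e$.
\end{lemma}

\begin{proof}
Let $d$ be the least distance between lifted scatterers. Cut the boundaries into arcs so short that the tangent lines at two points of one arc meet within $d/3$ of both points. Lift the trajectories so that they start from the same scatterer. For each of the two tangencies there are boundedly many choices of the arc containing it.

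Suppose that $e$ and $e'$ make the same choices. Move the earlier tangency point of each trajectory, along its tangent line, to a common point of the two lines. Do the same for the later one. The points move by at most $d/3$, so no segment changes direction. We obtain two broken lines with the same endpoints, whose intermediate vertices lie on the same scatterers. The quantity $E$ vanishes at both ends, so \eqref{energy} shows that corresponding segments have the same direction. Thus flight $0$ lies on the same oriented line for $e$ and $e'$, and $\pi e=\pi e'$.
\end{proof}

A single tangency, by contrast, can be deformed.

\begin{lemma}\label{slide}
Suppose that $e\in X$ has at most one tangency on flights $0,\dots,N-1$, and none at $q_0$. Then $\pi e$ lies on an open $C^1$ arc, with slopes in $[-k_2,-k_1]$, each point of which is $\pi e'$ for some $e'\in X$ with $e'_{[0,N)}=e_{[0,N)}$. If $e$ has a tangency on flight $j<N$, so does $e'$.
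\end{lemma}

\begin{proof}
If there is no tangency, the first $N$ symbols are constant near $\pi e$, and a straight segment will do. Otherwise let the tangency be with the scatterer $O$, and let $q_i$ be the last collision strictly before it. The map $T^i$ is smooth near $\pi e$. The nearby points whose $i$th outgoing ray is tangent to $O$ form a $C^1$ arc $\Gamma\subset\mathcal S_{i+1}$, to which (B1) applies. On one side of $\Gamma$ the ray hits $O$, and on the other it misses $O$.

The deflection at $O$ tends to $0$ near $\Gamma$. So on both sides the trajectory stays close to that of $e$, keeps its transversal collisions up to $q_N$, and meets no other scatterer. The first $N$ symbols are therefore those of $e$ on the hitting side if the tangency is at $q_{i+1}$, and on the missing side otherwise. Approximate a point of $\Gamma$ by regular points on that side, and let $e'$ be a limit of their itineraries.
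\end{proof}

\subsection{The pressure of critical words}

Let $u=u_{-n}\dots u_n$ be a word of \emph{radius} $n\ge1$. We call it \emph{singular} if some $e\in X$ with $e_{[-n,n]}=u$ has a tangency on flight $0$. We call it \emph{critical} if there are $e\in X$ and $0\le s\le n$ such that one of the following holds:
\begin{itemize}
\item[$(+)$] $e_{[-n,s]}=u_{[-n,s]}$, and $e$ has distinct tangencies on flights $0$ and $s$;
\item[$(-)$] $e_{[-s,n]}=u_{[-s,n]}$, and $e$ has distinct tangencies on flights $-s$ and $0$.
\end{itemize}

\begin{lemma}\label{crit}
Singular words are critical. The critical words of radius $n$ have total weight at most $Ce^{-\kappa(2n+1)/3}$.
\end{lemma}

\begin{proof}
Let $u$ be singular. The sequences $e$ with $e_{[-n,n]}=u$ and a tangency on flight $0$ form a compact set. Choose one that maximizes the $\theta$-coordinate of $\pi\sigma^{-n}e$. By Lemma \ref{slide} it has a second tangency on one of the flights $-n,\dots,n$. So $u$ is critical.

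For a word of type $(+)$, fix $u_{[0,n]}$. There are $n+1$ choices of $s$, then at most $C$ choices of $\pi e$ by Lemma \ref{double}, and then at most $Kn$ choices of $u_{[-n,0)}$ by (B2). Type $(-)$ is symmetric. By \eqref{weights} the total weight is at most $Cn^2Z_{n+1}e^{-\kappa n}$, which gives the bound.
\end{proof}

Let $\CB_m(R)$ be the set of words of length $m$ that contain disjoint critical subwords, each of radius at least $R$, of total length at least $m/3$.

\begin{lemma}\label{gap}
Put $\eta=\kappa/18$. There is $R_0$ such that $\sum_{u\in\CB_m(R_0)}\|u\|\le Ce^{-\eta m}$ for all $m$.
\end{lemma}

\begin{proof}
A word of $\CB_m(R)$ splits into $k\le m/(2R)$ critical words and at most $k+1$ arbitrary words, in one of at most $\binom m{2k}$ patterns. By Lemma \ref{crit} and \eqref{weights}, the total weight is at most
$$
e^{\eps m-\kappa m/9}\sum_{k\le m/(2R)}\binom m{2k}C^kC_\eps^{k+1}.
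$$
Take $\eps=\kappa/36$, and then $R$ so large that the sum is $O(e^{\kappa m/36})$.
\end{proof}

For $x\in X$, let $\rho(x)$ be the least $n\ge1$ such that $x_{[-n,n]}$ is not singular. Let $\bar\rho(x)$ be the least $n\geq1$ such that it is not critical. Both may be infinite, and $\rho\le\bar\rho$. A word of radius $n\geq1$ centered at $0$ in $x$ is singular exactly when $n<\rho(x)$. By compactness, $\rho(x)=\infty$ exactly when $x$ has a tangency on flight $0$. Define
\begin{align*}
G_R&=\{x:\ \rho(\sigma^jx)\le R+|j|\text{ for all }j\in\mathbb Z\},\\
\bar G&=\{x:\ \bar\rho(\sigma^jx)\le R_0+|j|\text{ for all }j\in\mathbb Z\}\subset G_{R_0},\\
X^*&=\{x\text{ regular}:\ \bar\rho(\sigma^jx)=o(|j|)\text{ as }|j|\to\infty\},\qquad G_R^*=G_R\cap X^*.
\end{align*}
The set $G_R$ is compact and consists of regular points. The set $X^*$ is invariant, and each of its points lies in $G_R$ for all large $R$.

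We shall use the fact that a finite family of intervals of integers has a disjoint subfamily covering at least half of its union.

\begin{lemma}\label{large}
If $\nu$ is ergodic and $P_\nu>-\eta$, then $\nu(G_{R_0})>0$ and $\nu(X^*)=1$.
\end{lemma}

\begin{proof}
Suppose that $\nu(\bar G)=0$. Then position $0$ lies almost surely in a critical subword of radius at least $R_0$. With probability greater than $0.9$, the radius can be taken below a fixed bound. By the ergodic theorem, with probability tending to $1$, such subwords of $x_{[0,m)}$ cover $2m/3$ positions, and then $x_{[0,m)}\in\CB_m(R_0)$. By the Shannon--McMillan--Breiman and ergodic theorems, with probability tending to $1$ we also have
$$\nu[x_{[0,m)}]\le\|x_{[0,m)}\|\,e^{-m(P_\nu-\eps)}.$$
Lemma \ref{gap} then gives $P_\nu\le-\eta$, a contradiction.

So $\nu(\bar G)>0$. Almost surely the distance from $j$ to the set of times of visits to $\bar G$ is $o(|j|)$. Since $\bar\rho(\sigma^jx)$ is at most $R_0$ plus this distance, $\nu(X^*)=1$.
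\end{proof}

\subsection{The subsystem $(Y,g)$}

Fix $R\ge R_0$.

\begin{lemma}\label{stable}
There is $\delta=\delta(R)>0$ with the following property. For every $y\in G_R^*$, the point $\pi y$ lies on the graph $W^s(y)$ of a function on $\{|r-r(\pi y)|\le\delta\}$ whose difference quotients lie in $[-k_2,-k_1]$. The points of $W^s(y)$ have symbols $y_{[-R,\infty)}$ and no tangency on the corresponding flights. Symmetrically, there is a graph $W^u(y)$ with difference quotients in $[k_1,k_2]$ and symbols $y_{(-\infty,R]}$.
\end{lemma}

\begin{proof}
Since $G_R$ is compact and regular, we can choose $\delta$, uniformly in $y$, so that the points of the ball $B=B(\pi y,2(1+k_2)\delta)$ have symbols $y_{[-R,R]}$ and no tangency on these flights. Consider the compact set
$$F_N=\{\pi e:\ e\in X,\ e_{[0,N)}=y_{[0,N)}\}.$$
If $e_{[0,N)}=y_{[0,N)}$ and $\pi e\in B$, then $e$ agrees with $y$ on $[-R,N)$.

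We claim that, for $N$ large, such an $e$ has at most one tangency on flights $0,\dots,N-1$. Suppose that it has two, on flights $j\le j'$. For each $1\le n\le R+j$, the word $y_{[j-n,j+n]}$ is critical of type $(+)$ if $j'-j\le n$, and singular otherwise. Hence $\bar\rho(\sigma^jy)>R+j$. As $y\in X^*$, this forces $j\le j_0$ for some $j_0$ depending only on $y$. If $N>2j_0+R$, the word $y_{[-R,2j+R]}$ is then singular. This contradicts $y\in G_R$.

Consider graphs through $\pi y$ that lie in $F_N$ and have difference quotients in $[-k_2,-k_1]$. Over $\{|r-r(\pi y)|\le\delta\}$ they stay in $B$. By the claim and Lemma \ref{slide}, such a graph can be prolonged at each endpoint in $B$. The family is also closed under limits. So one of these graphs is defined on the whole interval.

Let $W^s(y)$ be a uniform limit of such graphs as $N\to\infty$. Each of its points is $\pi e$ for some $e\in X$ with $e_{[-R,\infty)}=y_{[-R,\infty)}$. A tangency on a flight $j\ge0$ would make $y_{[-R,2j+R]}$ singular, so there is none. Time reversal gives $W^u(y)$.
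\end{proof}

The curve $W^s(y)$ is connected and avoids every $\mathcal S_n$, $n\geq0$. It is therefore an arc of a stable manifold \cite[Chapter 4]{CM}. Likewise $W^u(y)$ is an arc of an unstable manifold.

Call $t$ a \emph{good time} for $x$ if $\sigma^tx\in G_R$, that is, if $\rho(\sigma^jx)\le R+|j-t|$ for all $j$. The definitions give two observations, together with their mirror images.
\begin{itemize}
\item[(O1)] If $x\in G_R$ and $z\in X$ agrees with $x$ on $(-\infty,R]$, then $\rho(\sigma^jz)=\rho(\sigma^jx)$ for all $j\le0$.
\item[(O2)] If $0$ is good for $x$, then the goodness of a time $t\le0$ depends only on the values $\rho(\sigma^jx)$, $j\le0$. The conditions with $j\ge0$ hold automatically.
\end{itemize}
In particular, if $0$ and $m$ are good, the good times between them are determined by $x_{[-R,m+R]}$. Note also that a regular sequence whose two tails are tails of points of $X^*$ belongs to $X^*$.

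\begin{lemma}\label{glue}
There is $R'\ge R$ with the following property. Let $x,y\in G_R^*$ agree on $[-R',R']$. Then the sequence $z$ equal to $x$ on $(-\infty,0]$ and to $y$ on $[0,\infty)$ belongs to $G_R^*$. Its good times $t\le0$ are those of $x$, and its good times $t\ge0$ are those of $y$.
\end{lemma}

\begin{proof}
For $R'$ large, Lemma \ref{contr} makes $d(\pi x,\pi y)$ so small compared with $\delta$ that $W^u(x)$ and $W^s(y)$ intersect, by the intermediate value theorem. The intersection point is regular and has itinerary $z$. The other assertions follow from the observations above.
\end{proof}

We define a directed graph $\CG_R$. Its vertices are the finitely many words $x_{[-R',R']}$, $x\in G_R^*$. If $x\in G_R^*$ has first positive good time $m<\infty$, the word $x_{[-R',m+R']}$ is an edge of \emph{length} $m$ from $x_{[-R',R']}$ to $x_{[m-R',m+R']}$. A path $\gamma$ spells a word between its first and last junctions. We denote the length and the weight of this word by $|\gamma|$ and $\|\gamma\|$.

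By Lemma \ref{glue} and induction, every finite path is followed by a point of $G_R^*$, with the junctions as successive good times. Taking limits, every bi-infinite path spells a sequence of $X$. Its junctions are good because $G_R$ is closed. It has no other good time, because an edge determines the good times between its ends.

Let $Y\subset G_R$ be the set of these sequences with a junction at $0$. Let $\tau$ be the first return time to $Y$, and $g=\sigma^\tau$. We have shown that \emph{$(Y,g)$ is the edge shift of $\CG_R$}. Moreover $Y$ contains every point of $G_R^*$ that has infinitely many good times in both directions.

\begin{lemma}\label{tail}
The edges of length $m$ have total weight at most $C_Re^{-\eta m}$.
\end{lemma}

\begin{proof}
Let $0$ and $m$ be consecutive good times of $x$, and let $0<t<m$. There is $j$ with $\rho(\sigma^jx)>n:=R+|j-t|$. The word $x_{[j-n,j+n]}$ is singular, hence critical, and it covers $t$. As $0$ and $m$ are good, $n<R+|j|$ and $n<R+|j-m|$. So $0<j<m$ and $[j-n,j+n]\subset[-R,m+R]$. For $m$ large it follows that $x_{[-R,m+R]}\in\CB_{m+2R+1}(R_0)$. Boundedly many edges give the same word $x_{[-R,m+R]}$, and Lemma \ref{gap} applies.
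\end{proof}

Let $\nu$ be ergodic with $\nu(X^*)=1$ and $\nu(G_R)>0$. By recurrence, the vertices visited by $\nu$-typical orbits lie in one strongly connected component $\CH_R(\nu)$ of $\CG_R$.

\begin{lemma}\label{connect}
Let $\nu_1,\nu_2$ be ergodic measures carried by $X^*$, and let $u$ be a word. For all large $R$ we have $\CH_R(\nu_1)=\CH_R(\nu_2)$. Moreover this component contains two cycles whose lengths differ by $1$, and a path whose word contains $u$.
\end{lemma}

\begin{proof}
Choose $R_1$, and points $x,y\in G^*_{R_1}$ that are typical for $\nu_1$ and $\nu_2$ at every level $R\ge R_1$. Apply (B3) to $W^u(x)$ and $W^s(y)$. For every large $n$ we get a regular sequence $z$ that agrees with $x$ on $(-\infty,R_1]$, while $\sigma^nz$ agrees with $y$ on $[-R_1,\infty)$. Then $z\in X^*$, so $z$ and $\sigma^nz$ lie in $G_R$ for all large $R$.

By (O1) at level $R_1$ and (O2) at level $R$, the good times $t\le-R'$ of $x$ are good for $z$, with the same vertices. The same holds for $y$ and $\sigma^nz$ at times $t\ge R'$. So $z$ follows a path from $\CH_R(\nu_1)$ to $\CH_R(\nu_2)$. Exchanging $x$ and $y$ shows that the two components coincide.

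Taking $y=x$ and two consecutive values of $n$ gives two paths with the same endpoints, whose lengths differ by $1$. They can be closed up by a common path.

Finally, $u$ is the itinerary of a nonempty open subset of $M$, which contains an arc of a stable manifold. By (B3) this open set also contains a smooth arc of some $T^kW^u(x)$. Applying (B3) to that arc and to $W^s(x)$ gives a sequence $z$ as above which contains $u$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

{\bf The induced potential.} Let $R\ge R_0$ and let $\CH$ be a strongly connected subgraph of $\CG_R$. For each vertex fix a left-infinite path of $\CH$ ending there. For a path $x$ of $\CH$, let $x^*$ be obtained by replacing its past with the fixed one. For H\"older $\psi$ put
$$
\omega(x)=\sum_{j\ge0}\big(\psi(\sigma^jx)-\psi(\sigma^jx^*)\big),\qquad \hat\psi=S_\tau\psi-\omega+\omega\circ g .
$$
The function $\omega$ is bounded. The function $\hat\psi$ depends only on the future edges, and its oscillation on a cylinder of $k\ge1$ edges is at most $Ce^{-ck}$. By \eqref{weights}, $\kappa\tau-C\le-\hat\varphi\le C\tau$. By Lemma \ref{tail}, $\sum_{\text{edges}}\sup e^{\hat\varphi+\eps\tau}<\infty$ for $\eps<\eta$.

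We use the following facts \cite[Chapter 2]{MU} on such summable H\"older potentials, for a strongly connected graph with finitely many vertices. The pressure $\CP_\CH(\hat\varphi)$ is finite. It is the supremum of $h_\nu(g)+\int\hat\varphi\,d\nu$ over the $g$-invariant probabilities for which $\hat\varphi$ is integrable. There is a unique invariant Gibbs measure. If $\hat\varphi$ is integrable for it, as is the case here, it alone attains the supremum. For a full shift, its Jacobian has a H\"older logarithm and the transfer operator has a spectral gap on H\"older functions.

A $g$-invariant $\nu$ with $\int\tau\,d\nu<\infty$ is induced by a $\sigma$-invariant probability $\tilde\nu$. By Abramov's formula,
\begin{equation}\label{abramov}
h_\nu(g)+\int\hat\varphi\,d\nu=P_{\tilde\nu}\int\tau\,d\nu .
\end{equation}
Hence $\CP_\CH(\hat\varphi)\le0$, with equality exactly when the Gibbs measure of $\CH$ is induced by an equilibrium state of $\varphi$.

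\medskip
{\bf Uniqueness and support.} Equilibrium states exist because $X$ is a subshift, and their ergodic components are equilibrium states. Let $\mu$ be an ergodic one. By Lemma \ref{large} it is carried by $X^*$ and charges $Y$. By \eqref{abramov}, $\mu_Y$ is the Gibbs measure of $\CH_R(\mu)$, for every $R\ge R_0$. By Lemma \ref{connect}, two ergodic equilibrium states have the same component for large $R$, so they are equal.

The Gibbs property says that
\begin{equation}\label{gibbs}
C_R^{-1}\|\gamma\|\le\mu\{x\in Y:\ x\text{ begins with }\gamma\}\le C_R\|\gamma\|
\end{equation}
for every finite path $\gamma$ of $\CH_R(\mu)$. With Lemma \ref{connect}, this shows that $\mu$ charges all nonempty cylinders. By Lemma \ref{contr} it then charges all nonempty open subsets of $M$.

\medskip
{\bf Item 1.} Fix $R$ so large that $\CH=\CH_R(\mu)$ has cycles of consecutive lengths, and fix a vertex $w$ of $\CH$. Let $\Lambda$ be the set of points of $Y$ that start at $w$ and return to $w$ infinitely often in both directions. Its first return map is the full shift on the \emph{loops}, the paths from $w$ to $w$ that do not visit $w$ in between. The lengths of the loops have greatest common divisor $1$.

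Condition $\mu_\Lambda$ on any initial path. By \eqref{gibbs}, the probability of visiting $w$ within as many further edges as $\CH$ has vertices is bounded below. By \eqref{gibbs} and Lemma \ref{tail}, the conditional expectation of $e^{2\alpha\tau}$ on the next edge is at most $1+C\alpha$, for small $\alpha>0$. So the number $N$ of edges in the first loop has a geometric tail, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{moment}
\int e^{\alpha\r^1_\Lambda}\,d\mu_\Lambda\le\sum_{k\ge1}\mu_\Lambda(N=k)^{1/2}(1+C\alpha)^{k/2}<\infty
\end{equation}
for $\alpha$ small enough. By \eqref{gibbs}, $\sum_{\text{loops}}\|\gamma\|e^{\alpha|\gamma|}<\infty$. The preceding discussion therefore applies to the shift on loops, and $\mu_\Lambda$ is its Gibbs measure.

\medskip
{\bf Item 2.} Forgetting the past loops, we obtain a tower over a full shift. Its Jacobian has a H\"older logarithm, and its height has an exponential moment and greatest common divisor $1$. By \cite[Theorem 3]{Y2} there is $\beta<1$ such that, on this tower,
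$$|{\rm Cov}(F,F'\circ\sigma^n)|\le Ce^{-cn}\|F\|_\beta\|F'\|_\infty .$$
Here $\|\cdot\|_\beta$ is the Lipschitz norm for the distance $\beta^{s}$, where $s$ counts the common loops.

Approximate $\psi$ and $\chi$ by functions $\psi_k,\chi_k$ of the coordinates in $[-k,k]$, with errors exponentially small in $k$. Then $\psi_k\circ\sigma^k$ and $\chi_k\circ\sigma^k$ are functions on the tower. Points with $2k+1$ common loops have at least $2k+1$ common future symbols, so $\|\psi_k\circ\sigma^k\|_\beta\le C\beta^{-2k}\|\psi\|_\infty$. Taking $k=\lfloor\eps n\rfloor$ with $\eps$ small proves item 2.

\medskip
{\bf Item 3.} Let $\CH'$ be a strongly connected component of the graph $\CG_R$ with $w$ deleted. By uniqueness of $\mu$,
\begin{equation}\label{hole}
\CP_{\CH'}(\hat\varphi)<0 .
\end{equation}
The map $\eps\mapsto\CP_{\CH'}(\hat\varphi+\eps\tau)$ is convex and finite for $\eps<\eta$, hence continuous. So it is negative at some $\eta'\in(0,\eta)$, for all of the finitely many $\CH'$. By Lemma \ref{large} and \eqref{abramov}, \emph{every ergodic $\nu$ with $P_\nu>-\eta'$ charges $\Lambda$}. In other words, removing $\Lambda$ lowers the pressure.

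From now on, hats refer to the shift on loops. We may assume $\int\psi\,d\mu=0$. On H\"older functions of the future loops, define
$$
\CL_{t,S}F(x)=\sum_{\text{loops }\gamma}e^{\hat\varphi(\gamma x)+t\hat\psi(\gamma x)-S|\gamma|}F(\gamma x).
$$
Each term is an entire operator-valued function of $(t,S)$, of norm at most $C\|\gamma\|e^{C(|t|+|S|)|\gamma|}$ for $(t,S)$ bounded. By \eqref{moment}, the series is analytic near $(0,0)\in\mathbb C^2$. By perturbation theory \cite{HH}, so is its leading eigenvalue $\lambda(t,S)$. At the origin
$$\lambda=1,\qquad\partial_t\log\lambda=0,\qquad\partial_S\log\lambda=-1/\mu(\Lambda).$$
So the equation $\lambda(t,S(t))=1$ defines an analytic function $S(t)$ near $0$, and $S''(0)=\mu(\Lambda)\,\partial_t^2\log\lambda(0,0)$.

For small real $t$, formula \eqref{abramov} shows that $S(t)$ is the maximum of $P_\nu+t\int\psi\,d\nu$ over the ergodic measures that charge $\Lambda$. An ergodic equilibrium state $\nu$ of $\varphi+t\psi$ has $P_\nu\ge-2|t|\,\|\psi\|_\infty>-\eta'$, so it charges $\Lambda$. Hence $S(t)=P(\varphi+t\psi)$.

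The spectral method \cite{HH} gives the central limit theorem for $\hat\psi$ on the loop shift, with variance $\partial_t^2\log\lambda(0,0)$. This variance vanishes only if $\hat\psi$ is a coboundary, in which case $\psi$ is a measurable coboundary for $\sigma$. The central limit theorem passes from an induced system with square integrable return time to the original one, and the variance is divided by the mean return time \cite{MT}. This gives the variance $S''(0)$ and completes the proof. \qed

\section{Proofs of Theorems \ref{LD}, \ref{CLT} and \ref{per}}\label{others}

{\bf Proof of Theorem \ref{LD}.} After shifting $A$, we may assume that it depends only on nonnegative coordinates. Condition \eqref{H} is open in the uniform norm, so $J$ is well defined. For $t\in J$, let $\mu_t$ be the equilibrium state of $\varphi+t\one_A$. By Theorem \ref{main}, $p$ is analytic on $J$ and $p'(t)=\mu_t(A)\in(0,1)$.

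If $p''(t)=0$, then $\one_A-\mu_t(A)=f\circ\sigma-f$ with $f$ measurable. Then $e^{2\pi if}$ is an eigenfunction with eigenvalue $e^{-2\pi i\mu_t(A)}\ne1$, which contradicts mixing. So $p''>0$. The relation $\Psi(-p(t))=-t$ therefore defines an analytic function on the open interval $I$, with
\begin{equation}\label{deriv}
\Psi'=1/p'(t),\qquad \Psi''=p''(t)/p'(t)^3 .
\end{equation}
We must show that it is the free energy. Fix $t\in J$ and $\alpha=-p(t)$.

\emph{Upper bound.} We first show that, for every $\eps>0$ and every word $u$ of length $m$,
\begin{equation}\label{upper}
\mu[u]\le C_\eps e^{\eps m}\|u\| .
\end{equation}
Let $-a$ be the last good time $\le0$, and $m+b$ the first good time $\ge m$. By Lemma \ref{tail} and \eqref{gibbs}, $a$ and $b$ have exponential tails. Since $\|u\|\ge e^{-Cm}$, there is $L$ with $\mu(\max(a,b)>Lm)\le C\|u\|$. For fixed $a,b\le Lm$, the orbit follows a path that spells $u'uu''$, with $|u'|=a$ and $|u''|=b$. Boundedly many paths spell a given word. By \eqref{gibbs} this contributes at most $CZ_a\|u\|Z_b$. Summing over $a,b$ and using \eqref{weights} gives \eqref{upper}.

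Hence $\int e^{t'S_m\one_A}d\mu\le e^{m(p(t')+o(1))}$ for every $t'$. If $x\in A$ and $\r_A^n(x)=m$, then $S_m\one_A(x)=n$. So
$$
\int e^{\alpha\r^n_A}d\mu_A\le\frac{e^{-t'n}}{\mu(A)}\sum_{m\ge1}e^{m(\alpha+p(t')+o(1))}.
$$
The series converges when $t'<t$. Letting $t'\uparrow t$ shows that the upper limit is at most $-t$.

\emph{Lower bound.} The measure $\mu_t$ is carried by $X^*$, because $X^*$ does not depend on the potential. By Lemma \ref{connect}, choose $R$ with $\CH_R(\mu_t)=\CH_R(\mu)$. For $\mu_t$-almost every $x$, the gaps between good times around $0$ and $m$ are $o(m)$. So \eqref{gibbs} gives
$$\mu[x_{[0,m)}]\ge\exp\Big(m\int\varphi\,d\mu_t-o(m)\Big).$$

Put $a=\mu_t(A)$ and $m=\lceil(1+2\eps)n/a\rceil$. Consider the cylinders of length $m$ contained in $A\cap\{|\r^n_A-n/a|\le\eps n/a\}$ whose $\mu$-measure is at least $e^{m(\int\varphi\,d\mu_t-\eps)}$. By the Shannon--McMillan--Breiman and ergodic theorems for $\mu_t$, there are at least $e^{m(h_{\mu_t}-\eps)}$ of them for large $n$. As $h_{\mu_t}+\int\varphi\,d\mu_t=p(t)-ta$, the lower limit is at least
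$$\frac{\alpha+p(t)-ta}{a}-O(\eps)=-t-O(\eps).$$

Thus the free energy is $\Psi$. Since it is differentiable and strictly convex on $I$, the large deviation limits follow from the theorem of Plachky and Steinebach \cite{PS}, applied to $\pm\r_A^n$. \qed

\medskip
{\bf Proof of Theorem \ref{CLT}.} By Theorem \ref{main}, the sums $N_m=\sum_{k=1}^m\one_A\circ T^k$ satisfy the central limit theorem under $\mu$, with mean $m\mu(A)$ and variance $p''(0)>0$. By Eagleson's theorem \cite{Ea} the same holds under $\mu_A$. Now $\{\r^n_A\le m\}=\{N_m\ge n\}$. Taking $m=\lfloor n/\mu(A)+\xi\sqrt n\rfloor$ gives the normal limit with variance $p''(0)/\mu(A)^3$. By \eqref{deriv} this equals $\Psi''(0)$. \qed

\medskip
{\bf Proof of Theorem \ref{per}.} Take $\varphi=-h$, so that $\|u\|=e^{-h|u|}$, and take $R,w$ as in Section \ref{proofmain}. Periodic sequences whose orbit meets $Y$ are regular. Let $N_n$ be the number of those fixed by $\sigma^n$.

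Any other sequence $x$ fixed by $\sigma^n$ has an orbit that avoids $\bar G$. So each position lies in a critical subword of radius at least $R_0$. If $\bar\rho(\sigma^jx)>n/4$ for some $j$, the word of radius $\lfloor n/4\rfloor$ at $j$ is critical. Otherwise the critical subwords are arcs covering $\mathbb Z/n\mathbb Z$, and by Vitali's lemma disjoint ones cover a third of it. In both cases, for large $n$, a cyclic permutation of $x_{[0,n)}$ lies in $\CB_n(R_0)$. By Lemma \ref{gap} there are $O(ne^{(h-\eta)n})$ such sequences. It remains to estimate $N_n$.

Let $B(z)$ be the finite matrix whose $(v,v')$ entry is the sum of $z^{|\gamma|}$ over the edges $\gamma$ from $v$ to $v'$. It is analytic for $|z|<e^{-h+\eta}$, by Lemma \ref{tail}. Counting closed paths gives
$$
\exp\Big(-\sum_{n\ge1}N_n\frac{z^n}n\Big)=\det(1-B(z))=(1-f(z))\det(1-B'(z)),
$$
where $B'$ is obtained by deleting $w$, and $f(z)=\sum_{\text{loops}}z^{|\gamma|}$.

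By \eqref{hole}, $B'(e^{-h})$ has spectral radius less than $1$, so the last factor does not vanish on the disc $|z|\le e^{-h}$. The loop shift has zero pressure, so $f(e^{-h})=1$. The coefficients of $f$ are nonnegative and the lengths of the loops have greatest common divisor $1$. Hence $e^{-h}$ is the only zero of $1-f$ in that disc, and it is simple. So $\det(1-B(z))/(1-e^hz)$ is analytic and nonzero on a larger disc. Expanding its logarithm gives $N_n=e^{hn}+O(e^{(h-c)n})$. \qed

\end{document}
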